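\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{algo}{Algorithm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Sm}{\mathbf{S}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Dyes}{\mathcal{D}_{\mathrm{yes}}}
\newcommand{\Dno}{\mathcal{D}_{\mathrm{no}}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\clip}{clip}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\poly}{poly}
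\DeclareMathOperator{\polylog}{polylog}

\title{Adaptivity and the Distance to Monotonicity:\\ The Exponent Is One Third}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to polylogarithmic factors in the exponent, how many queries are needed to approximate the distance to monotonicity of a function $f:\{0,1\}^n\to\{0,1\}$ within a large constant factor.
\begin{itemize}
\item We give an adaptive algorithm that achieves a constant factor, with additive error $1/\poly(n)$, using $2^{\tilde O(n^{1/3})}$ queries. The best previous bound was $2^{\tilde O(\sqrt n)}$. Pallavoor, Raskhodnikova and Waingarten showed that \emph{non-adaptive} algorithms need $2^{n^{1/2-o(1)}}$ queries, so adaptivity gives a superpolynomial saving.
\item We show that the exponent $1/3$ is optimal: adaptive algorithms need $2^{\Omega(n^{1/3})}$ queries.
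\end{itemize}
The algorithm follows the two-stage scheme that Chen, Patel and Servedio introduced for conjunctions and juntas. A first stage finds structure relative to which the unknown target has effective degree $n^{2/3}$. A second stage runs a local estimator whose depth is the square root of that degree.
\end{abstract}

\tableofcontents

\section{Introduction}

\begin{quote}
Perhaps the mystery is a little too plain.

\hfill --- Edgar Allan Poe, \emph{The Purloined Letter}
\end{quote}

Measuring how far an object is from a property can be much harder than testing whether it has the property. Monotonicity of Boolean functions \cite{GGLRS} is a basic example. For constant $\eps$, about $\sqrt n$ queries distinguish monotone functions on $\{0,1\}^n$ from functions that are $\eps$-far from monotone \cite{KMS}. The corresponding problem of \emph{distance approximation}, or equivalently \emph{tolerant testing} \cite{PRR}, has resisted every attempt at an efficient algorithm.

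Write $\dist(f)$ for the least fraction of values of $f$ that must be changed to make it monotone. An \emph{$(R,\alpha)$-approximation algorithm} queries $f$ and, with probability at least $2/3$, outputs a number $\hat d$ with
\[
\dist(f)\le \hat d\le R\cdot\dist(f)+\alpha .
\]
Such an algorithm distinguishes $\dist(f)\le\eps_1$ from $\dist(f)\ge\eps_2$ whenever $\eps_2>R\eps_1+\alpha$.

\medskip\noindent{\bf Our work.}
We settle the query complexity of this problem when $R$ is a large constant. We first describe what was known.

With polynomially many queries, Pallavoor, Raskhodnikova and Waingarten \cite{PRW} achieve $R=\tilde O(\sqrt n)$, improving on Fattal and Ron \cite{FR}. For constant $R$, every published algorithm has $\sqrt n$ in the exponent. Agnostic learning gives $R=1$ with $2^{\tilde O(\sqrt n/\alpha)}$ queries, and Lange and Vasilyan \cite{LV} match this in running time. The local corrector of Lange, Rubinfeld and Vasilyan \cite{LRV}, run on the middle layers of the cube, gives $R=2$ with $2^{\sqrt n\cdot\polylog(n/\alpha)}$ queries.

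For non-adaptive algorithms the square root cannot be avoided. For every constant $\beta<1/2$, it is shown in \cite{PRW} that distinguishing distance $O(n^{\beta-1})$ from distance $\Omega(n^{-1/2})$ takes $2^{n^\beta}$ non-adaptive queries. Chen, De, Li, Nadimpalli and Servedio \cite{CDLNS} proved a non-adaptive lower bound of $2^{\Omega(n^{1/4}/\sqrt\eps)}$ for certain $\eps_1$ and $\eps_2-\eps_1$ of order $\eps\ge n^{-1/2}$. Both papers leave the adaptive case open.

Tolerant junta testing was recently in the same position, with a square root in the exponent that was optimal for non-adaptive testers \cite{NP}. Chen, Patel and Servedio \cite{CPS} lowered that exponent to $1/3$ by using adaptivity, and they obtained the same exponent for agnostically learning conjunctions (as did \cite{DKR}). We show that their strategy can be carried over to monotonicity, and that for monotonicity it is optimal.

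\subsection{Our results: An adaptive algorithm and a matching lower bound}

Our main result is the following.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that for every $\alpha\in(0,1/2]$ there is an adaptive $(C,\alpha)$-approximation algorithm that makes $2^{O(n^{1/3}\log^4(n/\alpha))}$ queries.
\end{theorem}

For $\alpha=1/n$ this is superpolynomially fewer queries than any non-adaptive algorithm can make, by the lower bound of \cite{PRW}. The second stage of our algorithm, run on its own, gives a warm-up result that is better when $\alpha$ is large.

\begin{theorem}\label{thm:warm}
For every $\alpha\in(0,1/2]$ there is a non-adaptive $(6,\alpha)$-approximation algorithm that makes $2^{O(n^{1/4}\alpha^{-1/2}\log^2(n/\alpha))}$ queries.
\end{theorem}

The better of these two algorithms is essentially optimal. Put
\[
T(n,\alpha):=\min\big\{n^{1/4}\alpha^{-1/2},\;n^{1/3}\big\}.
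\]

\begin{theorem}\label{thm:lower}
There are constants $\gamma,\alpha_0>0$ such that for all large $n$, all $R\ge1$ and all $\alpha\in(0,\alpha_0]$, every adaptive $(R,\alpha)$-approximation algorithm makes at least $\gamma\cdot2^{\gamma T(n,\alpha)/R}$ queries.
\end{theorem}

\begin{corollary}
For every constant $R\ge\max\{C,6\}$ and all $\alpha$ with $1/\poly(n)\le\alpha\le\alpha_0$, the query complexity of $(R,\alpha)$-approximating the distance to monotonicity is $2^{\tilde\Theta(T(n,\alpha))}$. In particular it is $2^{\tilde\Theta(n^{1/3})}$ when $\alpha\le n^{-1/6}$.
\end{corollary}

\subsection{Discussion}

\begin{remark}[What remains open]
The constant $C$ is large, and we do not know whether Theorem~\ref{thm:main} holds with $C$ close to $1$. Our bounds are also not tight when $R$ grows polynomially with $n$.
\end{remark}

\begin{remark}[Sources of the ideas]
The two-stage plan and its balance of parameters come from \cite{CPS}, and local estimators come from \cite{NP}. The directed Poincar\'e inequality on the cube, and the four-point inequality behind it, are due to Fei and Ferreira Pinto \cite{FF}, building on \cite{Fer}. We reprove them because we need more general energies. The accelerated method is Nesterov's \cite{Nes}. Reweighting edges and preconditioning by the resulting Laplacian are familiar from maximum flow algorithms \cite{CKMST,LRS}, where an exponent of $1/3$ also appears. Our hard instances are descendants of Talagrand's random DNFs \cite{Tal} and of the constructions in \cite{PRW,CDLNS}.
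\end{remark}

\section{Technical Overview}

\subsection{Overview of the warm-up}

The local estimators of \cite{NP,CPS} rest on a square-root saving. Once noise has removed the Fourier weight of a function above level $D$, a Chebyshev-type polynomial recovers its mean from a ball of radius about $\sqrt D$. Noise moves a point far away, but it is cheap because it can be sampled.

We use a nonlinear version of this saving. Up to a constant factor, $\dist(f)$ is the minimum over real functions $h$ of the squared distance from $h$ to $f$ plus the squared decrease of $h$ along the edges of the cube. This is a convex problem. We solve it by accelerated gradient descent, which is the nonlinear counterpart of Chebyshev iteration, and we smooth each gradient by a noise operator.

Suppose the correction that makes $f$ monotone has Dirichlet energy $D$ times its size. Then about $\sqrt D$ iterations suffice. The value of an iterate at a point depends on polynomially many values of the previous iterate, so the cost is $2^{\tilde O(\sqrt D)}$. Monotone functions have energy at most $\sqrt n$, which lets us take $D=\sqrt n/\alpha$.

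\subsection{Overview of the adaptive algorithm}

When the distance is small, $D$ can be as large as $n$. For example, the violations may lie in a thin sheet that almost any step of noise would leave. The junta tester of \cite{CPS} meets a similar obstacle. It spends $2^{\tilde O(k^{1/3})}$ queries to find a set of coordinates that should receive no noise, after which the relevant degree is $k^{2/3}$.

For monotonicity the directions to protect vary from point to point. We therefore replace the set of coordinates by a \emph{conductance} $c(e)\in(0,1]$ on each edge, and we replace noise by the random walk with these conductances. The algorithm has three steps.

\begin{enumerate}
\item[(i)] We erase a maximal matching of the violations of length at most $K\approx n^{1/3}$ and interpolate. The resulting function $f_0$ falls by at most $1/K$ along each edge.
\item[(ii)] We smooth $Kf_0$ into a \emph{potential} $p$ by solving a convex problem with a logarithmic edge term, and we set $c=1/(2+\Delta p)$, where $\Delta p$ is the increase of $p$ along the edge. These values can be computed from a ball of radius about $n^{1/3}$.
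\item[(iii)] We run the local estimator with conductances $c$. The walks depend on the answers of $f$, and the lower bound of \cite{PRW} shows that some such dependence is necessary.
\end{enumerate}

The optimality condition in (ii) says that $c$, viewed as a flow, has divergence only about $n/K\approx n^{2/3}$. Summation by parts then shows that \emph{every} monotone correction has energy at most about $n^{2/3}$ times its size. So step (iii) has depth about $n^{1/3}$.

The danger is that violations escape notice on edges of low conductance. But those are exactly the edges along which $p$ rises steeply, so adding a small multiple of $p$ repairs them. The right multiple depends on the size of the violation, so we get a different repair at each scale. A subadditivity property of edge energies (Lemma~\ref{lem:subadd}) merges these repairs into one.

\subsection{Overview of the lower bound}

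Our hard functions are unions of random terms. Each term consists of a monotone conjunction together with the condition that the majority of some other variables is $0$. An adaptive algorithm can learn any term it meets, and it can see that the term is not monotone.

What the algorithm cannot see is how much the upward closures of different terms overlap. In the far case they barely overlap. In the near case the terms come in families whose closures overlap so heavily that filling them in is cheap. The overlap occurs only where all members of the family are switched off, so finding two members of one family takes exponentially many queries.

\section{Preliminaries}

\subsection{Notation}

Let $V=\{0,1\}^n$ with $n\ge2$, and let $|x|$ be the Hamming weight of $x$. For $Y\subseteq V$ put $\vol(Y)=|Y|/2^n$. For $u,v:V\to\R$ put $\langle u,v\rangle=\E_x[u(x)v(x)]$ and $\|u\|^2=\langle u,u\rangle$. We write $t_+=\max(t,0)$, $t_-=\max(-t,0)$ and $\clip(t)=\min(1,t_+)$.

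Edges $e=(x,y)$ of the cube are directed upward, and $\Delta u(e)=u(y)-u(x)$. For a function $F$ on edges, define
\[
\Sm[F]=2^{-n}\sum_eF(e),\qquad \dv F(x)=\sum_{e\text{ into }x}F(e)-\sum_{e\text{ out of }x}F(e).
\]
We will often use the identities
\begin{equation}\label{eq:parts}
\langle \dv F,u\rangle=\Sm[F\,\Delta u],\qquad 2^{-n}\sum_{e=(x,y)}\big(u(x)+u(y)\big)=n\,\E[u].
\end{equation}
In particular $\Sm[1]=n/2$ and $\Sm[(\Delta u)^2]\le2n\|u\|^2$.

A \emph{violated pair} of $f$ is a pair $x\le y$ with $f(x)=1$ and $f(y)=0$. We write $\dist_2(u)$ for the distance in $\|\cdot\|$ from $u$ to the real-valued monotone functions.

\begin{fact}\label{fact:basic}
Let $f,g:V\to\{0,1\}$.
\begin{enumerate}
\item[(a)] If $f$ has $N$ disjoint violated pairs, then $\dist(f)\ge N/2^n$.
\item[(b)] $\dist(f)\le4\dist_2(f)^2$.
\item[(c)] If $g$ is monotone, then $\Sm[(\Delta g)^2]\le\sqrt n/2$.
\end{enumerate}
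\end{fact}
\begin{proof}
For (a), each pair contains a point that must be changed. For (b), threshold the nearest real monotone function at $1/2$. For (c), $\Sm[(\Delta g)^2]=\Sm[\Delta g]=\E[(2|x|-n)(g(x)-\frac12)]\le\sqrt n/2$.
\end{proof}

\subsection{Local computation of matchings}

We use the following theorem of Ghaffari \cite{Gha}, in the form stated in \cite{LV}.

\begin{theorem}\label{thm:lca}
There is an algorithm with the following behavior on graphs with $N$ vertices and maximum degree at most $d_{\max}$. Given a vertex and a random string shared by all calls, it inspects $\poly(d_{\max},\log N)$ neighbor lists and reports whether the vertex is matched. With probability at least $0.99$ over the string, the answers for all vertices agree with a single maximal matching.
\end{theorem}

\subsection{Accelerated descent with errors}

Let $0<\theta\le1$. A differentiable function $F$ on a finite-dimensional inner product space is \emph{$\theta$-regular} if, for all $u$ and $w$,
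\[
\tfrac{\theta^2}2\|w\|^2\le F(u+w)-F(u)-\langle\nabla F(u),w\rangle\le\tfrac12\|w\|^2 .
\]
Let $u^*$ be its minimizer and $F^*=F(u^*)$. An \emph{accelerated step with error $\xi$} maps a pair $(u,v)$ to $(u^+,v^+)$, where
\begin{equation}\label{eq:step}
\bar u=\frac{u+\theta v}{1+\theta},\qquad G=\nabla F(\bar u)+\xi,\qquad u^+=\bar u-G,\qquad v^+=(1-\theta)v+\theta\bar u-G/\theta .
\end{equation}
Put $\Gamma=F(u)-F^*+\frac{\theta^2}2\|v-u^*\|^2$, and define $\Gamma^+$ in the same way from $(u^+,v^+)$. The next lemma is standard \cite{Nes,SLB}.

\begin{lemma}\label{lem:accel}
We have $\sqrt{\Gamma^+}\le(1-\theta/2)\sqrt\Gamma+\|\xi\|$. Moreover $\|u-u^*\|$ and $\|\nabla F(\bar u)\|$ are at most $\sqrt{2\Gamma}/\theta$.
\end{lemma}
\begin{proof}
First let $\xi=0$, and put $w=(1-\theta)v+\theta\bar u$. Regularity gives $F(u^+)\le F(\bar u)-\frac12\|G\|^2$. By convexity of the squared norm,
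\[
\tfrac{\theta^2}2\|v^+-u^*\|^2\le\tfrac{\theta^2(1-\theta)}2\|v-u^*\|^2+\tfrac{\theta^3}2\|\bar u-u^*\|^2-\theta\langle G,w-u^*\rangle+\tfrac12\|G\|^2 .
\]
Since $\theta(v-\bar u)=\bar u-u$, we have
\begin{align*}
-\theta\langle G,w-u^*\rangle&=(1-\theta)\langle G,u-\bar u\rangle+\theta\langle G,u^*-\bar u\rangle\\
&\le(1-\theta)F(u)+\theta F^*-F(\bar u)-\tfrac{\theta^3}2\|\bar u-u^*\|^2 .
\end{align*}
Adding these bounds gives $\Gamma^+\le(1-\theta)\Gamma$.

Regularity also gives $\|\nabla F(z)\|^2\le2(F(z)-F^*)\le\|z-u^*\|^2$ for all $z$. Hence $\sqrt{F-F^*}$ is $(1/\sqrt2)$-Lipschitz. An error $\xi$ thus changes each of $\sqrt{F(u^+)-F^*}$ and $\frac\theta{\sqrt2}\|v^+-u^*\|$ by at most $\|\xi\|/\sqrt2$, and so it changes $\sqrt{\Gamma^+}$ by at most $\|\xi\|$.

Finally, $u$ and $v$ are within $\sqrt{2\Gamma}/\theta$ of $u^*$. So is their convex combination $\bar u$, and $\|\nabla F(\bar u)\|\le\|\bar u-u^*\|$.
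\end{proof}

\section{Warm-Up: A Non-Adaptive Algorithm}

In this section we prove Theorem~\ref{thm:warm}. We develop both of its tools in the generality that Section~\ref{sec:adaptive} needs.

\subsection{Edge energies}

\begin{definition}
An \emph{edge energy} is a functional $\calE(u)=\Sm[\phi_{i(e)}(\Delta u(e))]$, where $i(e)$ is the direction of $e$, and $\phi_1,\dots,\phi_n:\R\to\R$ are convex, non-increasing and continuously differentiable. Its \emph{value} at $v:V\to\R$ is
\[
\val_\calE(v)=\min_u\big\{\tfrac12\|u-v\|^2+\calE(u)\big\}.
\]
\end{definition}

The following lemma extends an inequality from \cite{FF}.

\begin{lemma}\label{lem:cross}
Any two edge energies $\calE,\calE'$ satisfy $\langle\nabla\calE(u),\nabla\calE'(u)\rangle\ge0$ for every $u$.
\end{lemma}
\begin{proof}
Let $\calE$ and $\calE'$ be given by $(\phi_i)$ and $(\psi_i)$. Write $\Delta_iu(x)$ for the value of $\Delta u$ on the edge at $x$ in direction $i$. Then $\nabla\calE(u)(x)=\sum_i(2x_i-1)\phi_i'(\Delta_iu(x))$, so the inner product is the sum over $i,j$ of
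\[
\E\big[(2x_i-1)(2x_j-1)\,\phi_i'(\Delta_iu(x))\,\psi_j'(\Delta_ju(x))\big].
\]
If $i=j$, the term is non-negative because both derivatives are non-positive.

If $i\ne j$, fix all other coordinates. Let $a_0,a_1$ be the values of $\Delta_iu$ at $x_j=0,1$, and let $b_0,b_1$ be the values of $\Delta_ju$ at $x_i=0,1$. The average over $(x_i,x_j)$ is
\[
\tfrac14\big(\phi_i'(a_1)-\phi_i'(a_0)\big)\big(\psi_j'(b_1)-\psi_j'(b_0)\big).
\]
This is non-negative, because $a_1-a_0=b_1-b_0$ and both derivatives are non-decreasing.
\end{proof}

\begin{lemma}[Subadditivity]\label{lem:subadd}
If $\calE=\sum_j\calE_j$ is a finite sum of edge energies, then $\val_\calE(v)\le\sum_j\val_{\calE_j}(v)$ for every $v$.
\end{lemma}
\begin{proof}
Let $u^*$ attain $\val_\calE(v)$, and put $y_j=\nabla\calE_j(u^*)$. Then $y:=\sum_jy_j$ equals $v-u^*$. By Lemma~\ref{lem:cross}, $\|y_j\|^2\le\langle y_j,y\rangle$. For every $u$, convexity gives
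\begin{align*}
\tfrac12\|u-v\|^2+\calE_j(u)&\ge\tfrac12\|u-v\|^2+\langle y_j,u-v\rangle+\langle y_j,y\rangle+\calE_j(u^*)\\
&\ge-\tfrac12\|y_j\|^2+\langle y_j,y\rangle+\calE_j(u^*)\ \ge\ \tfrac12\langle y_j,y\rangle+\calE_j(u^*).
\end{align*}
Summing over $j$ gives $\sum_j\val_{\calE_j}(v)\ge\frac12\|y\|^2+\calE(u^*)=\val_\calE(v)$.
\end{proof}

\begin{corollary}[Directed Poincar\'e inequality, cf.~\cite{FF}]\label{cor:poincare}
Every $u:V\to\R$ satisfies $\dist_2(u)^2\le\frac12\Sm[(\Delta u)_-^2]$. Hence, for every Boolean $v$ and every real $u$,
\[
\dist(v)\le6\big(\|u-v\|^2+\Sm[(\Delta u)_-^2]\big).
\]
\end{corollary}
\begin{proof}
For $t>0$ let $\calE_i(w)=t\,\Sm[\mathbf 1_{i(e)=i}(\Delta w)_-^2]$. Replace the two values of $u$ on each decreasing edge in direction $i$ by their average. The result has zero energy, which shows that $\val_{\calE_i}(u)\le\frac14\Sm[\mathbf 1_{i(e)=i}(\Delta u)_-^2]$. By Lemma~\ref{lem:subadd}, some $w_t$ satisfies
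\[
\tfrac12\|w_t-u\|^2+t\,\Sm[(\Delta w_t)_-^2]\le\tfrac14\Sm[(\Delta u)_-^2].
\]
Any limit point of $w_t$ as $t\to\infty$ is monotone, which proves the first claim. The second follows from $\dist_2(v)\le\|u-v\|+\dist_2(u)$, Cauchy--Schwarz and Fact~\ref{fact:basic}(b).
\end{proof}

\subsection{A nonlinear local estimator}

Fix conductances $c(e)\in[0,1]$, functions $b,b':V\to[0,1]$, and parameters $\lambda\ge1$ and $\sigma\in(0,1]$. Define
\begin{equation}\label{eq:Phi}
\Phi_0(h)=\|h-b\|^2+\lambda\,\Sm[c\,(\Delta h)_-^2],\qquad
\Phi(h)=\Phi_0(h)+\sigma\,\Sm[c\,(\Delta(h-b'))^2].
\end{equation}

\begin{proposition}\label{prop:local}
There is an algorithm that makes $\exp\big(O(\sqrt{\lambda/\sigma}\,\log^2\frac{\lambda n}{\sigma\alpha})\big)$ oracle calls to $c,b,b'$ and, with probability at least $0.9$, outputs $\hat w$ with
\[
\min_{h:V\to[0,1]}\Phi_0(h)-\alpha\ \le\ \hat w\ \le\ \min_{h:V\to\R}\Phi(h)+2\alpha .
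\]
The points at which it calls $b$ and $b'$ depend only on $c$ and on its random choices.
\end{proposition}

\begin{proof}
We work with the inner product
\[
\langle u,v\rangle_H=\langle u,v\rangle+\lambda\Sm[c\,\Delta u\,\Delta v]=\langle Hu,v\rangle,\qquad Hu=u+\lambda\dv(c\,\Delta u).
\]
With $B=1+2\lambda n$ we have $I\preceq H\preceq BI$. The first-order Taylor remainder of $\Phi$ in direction $w$ lies between $\|w\|^2+\sigma\Sm[c(\Delta w)^2]$ and $\|w\|^2+(\lambda+\sigma)\Sm[c(\Delta w)^2]$. So $F=\Phi/4$ is $\theta$-regular for $\langle\cdot,\cdot\rangle_H$, with $\theta^2=\sigma/(2\lambda)$. Its gradient for this inner product is $H^{-1}\nabla F$, where $\nabla F$ is the gradient for $\langle\cdot,\cdot\rangle$. The value $\nabla F(h)(x)$ depends only on $h,b,b'$ at $x$ and its neighbors, and on $c$ at the edges incident to $x$.

The operator $H^{-1}$ is a noise operator. Let $P$ be the symmetric Markov chain that picks a uniformly random incident edge $e$ and crosses it with probability $c(e)$. Then $H=(1+\lambda n)I-\lambda nP$. Hence $H^{-1}=\E[P^\tau]$, where $\tau\in\{0,1,\dots\}$ is geometric with mean $\lambda n$. A \emph{walk} from $x$ means $\tau$ steps of $P$, with a fresh $\tau$.

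\begin{algo}[Local estimator]\label{alg:local}
Let $M=\lceil32B^2/\theta^4\rceil$, and let $t^*$ be a large constant times $\theta^{-1}\log(\lambda n/\alpha)$.
\begin{enumerate}
\item Associate $M$ independent walks from $x$ with each pair $(t,x)$, where $0\le t<t^*$ and $x\in V$.
\item Let $u_0=v_0=b'$. Define $(u_{t+1},v_{t+1})$ from $(u_t,v_t)$ by \eqref{eq:step}, taking $G(x)$ to be the average of $\nabla F(\bar u_t)$ over the endpoints of the walks for $(t,x)$.
\item Let $h=\clip(u_{t^*})$. Estimate $\Phi_0(h)$ from $O((\lambda n/\alpha)^2)$ uniformly random points, and output the estimate.
\end{enumerate}
Walks are drawn, and iterates are evaluated, only when they are first needed.
\end{algo}

\emph{Correctness.}
Condition on the walks of the steps before $t$, and let $\xi_t=G-H^{-1}\nabla F(\bar u_t)$. Each $\xi_t(x)$ has mean zero, and a walk from a uniform point ends at a uniform point. So $\E\|\xi_t\|^2\le\|\nabla F(\bar u_t)\|^2/M$. By Lemma~\ref{lem:accel},
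\[
\E\|\xi_t\|_H^2\le\frac BM\|\nabla F(\bar u_t)\|^2\le\frac{B^2}M\|H^{-1}\nabla F(\bar u_t)\|_H^2\le\frac{2B^2\Gamma_t}{M\theta^2}\le\frac{\theta^2}{16}\Gamma_t .
\]
The same lemma now gives $\E\sqrt{\Gamma_{t+1}}\le(1-\theta/4)\E\sqrt{\Gamma_t}$. Also $\Gamma_0\le2F(b')\le\lambda n$. By Markov's inequality, with probability at least $0.99$ we have $\Gamma_{t^*}\le\alpha/4$, and then $\Phi(u_{t^*})\le\min\Phi+\alpha$.

Clipping does not increase either term of $\Phi_0$, so $\Phi_0(h)\le\min\Phi+\alpha$. Finally, $\Phi_0(h)$ is the average over $x$ of a quantity in $[0,B]$ that depends on $x$ and its neighbors. So Step~3 has error at most $\alpha$ with probability at least $0.99$.

\emph{Efficiency.}
Evaluating $(u_{t+1},v_{t+1})$ at one point takes $M$ walks and at most $1+M(n+1)$ evaluations of $(u_t,v_t)$. A walk makes $\lambda n$ calls to $c$ in expectation. So the expected number of oracle calls is $\poly(\lambda n/\alpha)\cdot(Mn)^{O(t^*)}$. We abort if the number of calls exceeds $100$ times this bound.
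\end{proof}

\subsection{Proof of Theorem~\ref{thm:warm}}

Apply Proposition~\ref{prop:local} with $c\equiv1$, $b=f$, $b'=0$, $\lambda=1$ and $\sigma=\alpha/\sqrt n$. The queries to $f$ are non-adaptive. By Corollary~\ref{cor:poincare}, $\min\Phi_0\ge\dist(f)/6$. If $g$ is a closest monotone function to $f$, then $\Phi(g)\le\dist(f)+\alpha/2$ by Fact~\ref{fact:basic}(c). So $6(\hat w+\alpha)$ lies between $\dist(f)$ and $6\dist(f)+21\alpha$. Replacing $\alpha$ by $\alpha/21$ completes the proof.\qed

\section{A $2^{\tilde O(n^{1/3})}$-Query Adaptive Algorithm}\label{sec:adaptive}

In this section we prove Theorem~\ref{thm:main}. Write $d=\dist(f)$. Our parameters are
\[
L=\lceil\log_2(n/\alpha)\rceil,\qquad\kappa=\lceil n^{1/3}\rceil,\qquad K=9\kappa L,\qquad D=8nL/\kappa,\qquad\lambda=L^3 .
\]
Note that $2^{-L}\le\alpha/n$.

\subsection{Removing short violations}

Consider the graph whose edges are the violated pairs of $f$ at Hamming distance at most $K$. Let $Z$ be the set of matched vertices in the maximal matching given by Theorem~\ref{thm:lca}. We condition throughout on the event that this theorem succeeds.

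Let $\ell(x)$ be the least distance from $x$ to a point $a\le x$ with $f(a)=1$ and $a\notin Z$. If there is no such point, let $\ell(x)=\infty$. Define
\[
f_0(x)=\big(1-\ell(x)/K\big)_+ .
\]

\begin{lemma}\label{lem:short}
We have $\vol(Z)\le2d$, $f_0=f$ outside $Z$, and $\Delta f_0\ge-1/K$ on every edge. Membership of a point in $Z$, and the value of $f_0$ at a point, can be computed with $n^{O(K)}$ queries.
\end{lemma}
\begin{proof}
The first claim is Fact~\ref{fact:basic}(a). Let $x\notin Z$. If $f(x)=1$, then $\ell(x)=0$. If $f(x)=0$, then $\ell(x)>K$ because the matching is maximal. So $f_0(x)=f(x)$. Along an edge, $\ell$ increases by at most $1$, which gives the third claim. The last claim holds because a ball of radius $K$ has at most $(n+1)^K$ points.
\end{proof}

\subsection{Finding the conductances}

Let $\Psi(t)=-\ln(2+t)$ for $t\ge-1$, and $\Psi(t)=-(t+1)$ for $t<-1$. This function is convex and decreasing. Its derivative takes values in $[-1,0)$ and is $1$-Lipschitz. Define the \emph{potential} $p:V\to\R$ as the minimizer of
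\begin{equation}\label{eq:pot}
\frac n{2\kappa^2}\|p-Kf_0\|^2+\Sm[\Psi(\Delta p)] .
\end{equation}
From it we define
\[
q=p-Kf_0,\qquad c=-\Psi'(\Delta p),\qquad b=\clip(3p/K-1),\qquad X=\{x:|q(x)|>K/3\}.
\]

\begin{lemma}\label{lem:pot}
The following hold.
\begin{enumerate}
\item[(a)] $\dv c=(n/\kappa^2)\,q$.
\item[(b)] On every edge, $\Delta p\ge-1$, and hence $c=1/(2+\Delta p)$.
\item[(c)] $\|q\|\le\kappa$ and $\vol(X)\le4^{-L}$.
\item[(d)] $b=f$ outside $Z\cup X$, and $c\,|\Delta b|\le3/K$ on every edge.
\end{enumerate}
\end{lemma}
\begin{proof}
The edge energy $\calE(u)=\Sm[\Psi(\Delta u)]$ has $\nabla\calE(p)=-\dv c$. So (a) is the first-order condition for \eqref{eq:pot}.

For (b), consider the edge energy $\calE'(u)=\Sm[(\Delta u+1)_-^2]$. It vanishes at $Kf_0$ by Lemma~\ref{lem:short}. By (a), $Kf_0-p=(\kappa^2/n)\nabla\calE(p)$. Convexity and Lemma~\ref{lem:cross} give
\[
0=\calE'(Kf_0)\ge\calE'(p)+\frac{\kappa^2}n\langle\nabla\calE'(p),\nabla\calE(p)\rangle\ge\calE'(p).
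\]
So $\calE'(p)=0$, which is (b).

For (c), Lemma~\ref{lem:short} gives $\Delta q\le\Delta p+1$, so $c\,\Delta q\le1$ on every edge. Let $r\ge1$ be an integer. On an edge $(x,y)$ with $\Delta q>0$, the mean value theorem gives
\[
c\,\Delta(q^{2r-1})\le(2r-1)\big(q(x)^{2r-2}+q(y)^{2r-2}\big).
\]
On all other edges the left side is non-positive, so the same bound holds. By (a) and \eqref{eq:parts},
\[
\frac n{\kappa^2}\E[q^{2r}]=\Sm[c\,\Delta(q^{2r-1})]\le(2r-1)\,n\,\E[q^{2r-2}].
\]
Thus $\E[q^2]\le\kappa^2$ and $\E[q^{2L}]\le(2L\kappa^2)^L$. Since $(K/3)^2\ge8L\kappa^2$, Markov's inequality gives $\vol(X)\le4^{-L}$.

For (d), outside $Z\cup X$ we have $|p/K-f|\le1/3$, so $b=f$. Also $|\Delta b|\le3|\Delta p|/K$, and $c\,|\Delta p|\le1$ by (b).
\end{proof}

From now on, $\Phi_0$ and $\Phi$ are the functionals \eqref{eq:Phi} for these $c$, $b$ and $\lambda$, with $b'=b$ and $\sigma=1/D$.

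\subsection{Monotone corrections have low energy}

The next lemma plays the role of the degree bound $k^{2/3}$ in \cite{CPS}.

\begin{lemma}\label{lem:energy}
Let $g:V\to\{0,1\}$ be monotone, and let $Y=\{x:g(x)\ne b(x)\}$. Then
\[
\Sm[c\,(\Delta(g-b))^2]\le D\,\big(\vol(Y)+2^{-L}\big).
\]
\end{lemma}
\begin{proof}
Let $u=g-b$. This function is supported on $Y$ and satisfies $|u|\le1$. Hence
\[
\Sm[c(\Delta u)^2]\le2\,\Sm[c\,|\Delta u|]=2\,\Sm[c\,\Delta u]+4\,\Sm[c\,(\Delta u)_-].
\]
For the first term, Lemma~\ref{lem:pot}(a) and (c), with Cauchy--Schwarz on $X$, give
\[
\Sm[c\,\Delta u]=\frac n{\kappa^2}\langle q,u\rangle\le\frac n{\kappa^2}\Big(\frac K3\vol(Y)+\kappa\,2^{-L}\Big).
\]
For the second term, $\Delta g\ge0$ implies $(\Delta u)_-\le|\Delta b|$, and $\Delta u$ vanishes on edges that do not touch $Y$. So $\Sm[c(\Delta u)_-]\le(3/K)\,n\vol(Y)$ by Lemma~\ref{lem:pot}(d). The total is at most
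\[
\Big(\frac{6nL}\kappa+\frac{4n}{3\kappa L}\Big)\vol(Y)+\frac{2n}\kappa2^{-L}\le D\big(\vol(Y)+2^{-L}\big).\qedhere
\]
\end{proof}

\begin{corollary}\label{cor:complete}
If $g$ is a closest monotone function to $f$, then $\Phi(g)\le6d+3\alpha$.
\end{corollary}
\begin{proof}
We have $\vol(Y)\le d+\vol(Z)+\vol(X)\le3d+\alpha$. Since $\Phi_0(g)\le\vol(Y)$, Lemma~\ref{lem:energy} gives $\Phi(g)\le2\vol(Y)+\alpha$.
\end{proof}

\subsection{Low conductances do not hide violations}

\begin{lemma}\label{lem:sound}
There is an absolute constant $C_1$ such that every $h:V\to[0,1]$ satisfies
\[
d\le C_1\big(\Phi_0(h)+\vol(Z)+\alpha\big).
\]
\end{lemma}
\begin{proof}
Let $\rho=\|h-f\|^2$ and $\delta=1/(12L)$. By Lemma~\ref{lem:pot}(c) and (d),
\begin{equation}\label{eq:rho}
\rho\le2\Phi_0(h)+2\vol(Z)+2\alpha .
\end{equation}

\emph{Rounding.}
Choose $\tau$ uniformly from $[1/3,2/3]$. A point $x$ has $|h(x)-\tau|\le2\delta$ with probability at most $12\delta=1/L$. This can happen only if $h(x)\in[1/6,5/6]$, and such points have volume at most $36\rho$. So we may fix $\tau$ with
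\begin{equation}\label{eq:tau}
\vol\{|h-\tau|\le2\delta\}\le36\rho/L .
\end{equation}
Let $v=\mathbf 1[h>\tau]$. Then $\vol\{v\ne f\}\le9\rho$, so $d\le9\rho+\dist(v)$.

\emph{Splitting into scales.}
For an interval $I\subseteq[0,\infty)$, let
\[
\phi_I(t)=\int_I(t_--r)_+\,dr\qquad\text{and}\qquad\calE_I(u)=\Sm[\phi_I(\Delta u)].
\]
Each $\calE_I$ is an edge energy. We partition $[0,\infty)$ into the intervals
\[
I_{\rm top}=\Big[\frac2K,\infty\Big),\qquad I_s=\Big[\frac1s,\frac2s\Big)\ \text{ for }s=K,2K,\dots,2^{L-1}K,\qquad I_{\rm bot}=\Big[0,\frac1{2^{L-1}K}\Big).
\]
The corresponding functions $\phi_I(t)$ sum to $\frac12t_-^2$. By Corollary~\ref{cor:poincare} and Lemma~\ref{lem:subadd},
\begin{equation}\label{eq:split}
\dist(v)\le12\sum_I\val_{\calE_I}(v).
\end{equation}
We bound each value with a separate test function.

\emph{The two extreme intervals.}
For $I_{\rm top}$ we use $f_0$, which has zero energy by Lemma~\ref{lem:short}. So the value is at most $\frac12\|f_0-v\|^2\le\frac12(\vol(Z)+9\rho)$. For $I_{\rm bot}$ we use $v$ itself. Here $\phi_{I_{\rm bot}}(t)\le2^{-L}t_-$, so the value is at most $2^{-L}n/2\le\alpha$.

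\emph{The interval $I_s$.}
We use
\[
u_s=\clip\Big(\frac{h-\tau}\delta+\frac p{2s}\Big).
\]
Outside $X$ we have $-K/3\le p\le4K/3$, so $|p|/(2s)\le2/3$. Hence $u_s=v$ at every point outside $X$ with $|h-\tau|>2\delta$. By \eqref{eq:tau},
\[
\|u_s-v\|^2\le4^{-L}+36\rho/L .
\]
Next we bound the energy. By Lemma~\ref{lem:pot}(b), $\Delta p=1/c-2$. So the argument of $\clip$ changes along an edge by
\[
\frac{\Delta h}\delta+\frac1{2sc}-\frac1s .
\]
The function $\clip$ is non-decreasing and $1$-Lipschitz, and $\phi_{I_s}(t)\le\frac1s(t_--\frac1s)_+$. Using the inequality $(A-A')_+\le A^2/(4A')$ for $A'>0$, we get
\[
\phi_{I_s}(\Delta u_s)\le\frac1s\Big(\frac{(\Delta h)_-}\delta-\frac1{2sc}\Big)_+\le\frac{c\,(\Delta h)_-^2}{2\delta^2}=72L^2\,c\,(\Delta h)_-^2 .
\]

Summing over the $L$ values of $s$, and recalling that $\lambda=L^3$, we obtain
\[
\sum_s\val_{\calE_{I_s}}(v)\le\tfrac12L\,4^{-L}+18\rho+72\lambda\,\Sm[c(\Delta h)_-^2]\le\alpha+18\rho+72\,\Phi_0(h).
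\]
The lemma follows from \eqref{eq:split}, \eqref{eq:rho} and $d\le9\rho+\dist(v)$.
\end{proof}

\subsection{Putting it all together}

The algorithm uses a locally computable approximation to $p$.

\begin{lemma}\label{lem:approx}
There is a function $\tilde p$ with $\|\tilde p-p\|\le\alpha/(11\lambda n)$ whose value at each point can be computed from the values of $f_0$ within distance $O(\kappa L)$ of that point.
\end{lemma}
\begin{proof}
The objective \eqref{eq:pot}, divided by $3n$, is $\theta$-regular with $\theta=1/(\sqrt3\kappa)$. Run exact accelerated steps from $u=v=Kf_0$. Initially $\Gamma\le\|q\|^2\le\kappa^2$. By Lemma~\ref{lem:accel}, the iterate $u$ is close enough to $p$ after $O(\kappa L)$ steps, and we take it as $\tilde p$. Each step at a point reads only that point and its neighbors.
\end{proof}

Put $\tilde c=-\Psi'(\Delta\tilde p)\in(0,1]$ and $\tilde b=\clip(3\tilde p/K-1)$. Let $\tilde\Phi_0$ and $\tilde\Phi$ be obtained from $\Phi_0$ and $\Phi$ by using $\tilde c,\tilde b$ in place of $c,b$.

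\begin{algo}[The adaptive algorithm]\label{alg:main}
\leavevmode
\begin{enumerate}
\item Draw the random string for Theorem~\ref{thm:lca}. This fixes $Z,f_0,\tilde p,\tilde c$ and $\tilde b$, which are evaluated on demand.
\item Compute an estimate $\hat z$ of $\vol(Z)$ from $O(1/\alpha^2)$ random points.
\item Run Algorithm~\ref{alg:local} with conductances $\tilde c$, with $b=b'=\tilde b$, and with $\lambda=L^3$ and $\sigma=1/D$. Let $\hat w$ be its output.
\item Output $\hat d=C_1(\hat w+\hat z+4\alpha)$.
\end{enumerate}
\end{algo}

\subsubsection{Efficiency}

By Lemmas~\ref{lem:short} and~\ref{lem:approx}, one value of $\tilde c$ or $\tilde b$ costs $n^{O(\kappa L)}$ queries to $f$. Since $\sqrt{\lambda D}=O(n^{1/3}L^2)$, Step~3 needs $\exp(O(n^{1/3}L^4))$ such values. The total number of queries is therefore $\exp(O(n^{1/3}L^4))$.

\subsubsection{Correctness and proof of Theorem~\ref{thm:main}}

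Let $\eta=\|\tilde p-p\|$. Then $\E|\tilde b-b|\le\eta$, and by \eqref{eq:parts} both $\Sm[|\tilde c-c|]$ and $\Sm[|\Delta(\tilde b-b)|]$ are at most $n\eta$. So for $h:V\to[0,1]$, the three terms of $\Phi(h)$ change by at most $2\eta$, $\lambda n\eta$ and $8n\eta$ when we pass to $\tilde\Phi(h)$. Hence
\[
|\tilde\Phi(h)-\Phi(h)|\le\alpha\qquad\text{and}\qquad|\tilde\Phi_0(h)-\Phi_0(h)|\le\alpha .
\]

With probability at least $2/3$, Theorem~\ref{thm:lca} and Proposition~\ref{prop:local} both succeed and $|\hat z-\vol(Z)|\le\alpha$. Assume that this happens. Then $\hat w\ge\min_{h:V\to[0,1]}\Phi_0(h)-2\alpha$, so Lemma~\ref{lem:sound} gives $d\le\hat d$.

In the other direction, Corollary~\ref{cor:complete} gives $\hat w\le\tilde\Phi(g)+2\alpha\le6d+6\alpha$, and Lemma~\ref{lem:short} gives $\hat z\le2d+\alpha$. So $\hat d\le8C_1d+11C_1\alpha$. Running Algorithm~\ref{alg:main} with $\alpha/(11C_1)$ in place of $\alpha$ proves the theorem with $C=8C_1$.\qed

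\section{A Matching Lower Bound for Adaptive Algorithms}

In this section we prove Theorem~\ref{thm:lower}. Adding an irrelevant variable does not change the distance to monotonicity, so we may assume that $n$ is even. Fix an odd integer $m$ and an integer $k$ with
\[
\sqrt n\le m\le n^{2/3}/4\qquad\text{and}\qquad1\le k\le\sqrt m .
\]
Let $W=\lfloor n/m\rfloor$, so that $4\sqrt m\le W\le\sqrt n$. Define the \emph{slab}
\[
U=\{x:n/2\le|x|\le n/2+W\}.
\]
It has $\vol(U)=\Theta(\sqrt n/m)$.

\subsection{The two distributions}

A \emph{term} is a sequence $\omega=(a_1,b_1,\dots,a_m,b_m)$ of distinct coordinates. It \emph{covers} $x$ if $x_{a_i}=1$ for all $i$. Put $\zeta_\omega(x)=\sum_ix_{b_i}$. The term is \emph{visible} at $x$ if it covers $x$ and $\zeta_\omega(x)<m/2$.

The \emph{family} of $\omega$ consists of the $2^m$ terms obtained by swapping $a_i$ with $b_i$ for any set of indices $i$. If $\omega$ covers $x$ and $\zeta_\omega(x)=j$, then exactly $2^j$ members of its family cover $x$, and all of them have $\zeta=j$.

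Given a set of \emph{present} terms, define $f$ to be $0$ below the slab and $1$ above it. For $x\in U$, let $f(x)=1$ if and only if some present term is visible at $x$. Note that $\dist(f)\le\vol(U)$ always.

Write $(w)_m=w(w-1)\cdots(w-m+1)$. A point of weight $w$ is covered by $(w)_m(n-m)_m$ terms. Put $\nu_w=\pi\,(w)_m(n-m)_m$, where $\pi$ is chosen so that $\nu_{n/2+W}=1/2$. Since $1\le\nu_{w+1}/\nu_w\le1+3m/n$ in the slab, we have $e^{-3}/2\le\nu_w\le1/2$ there. Let $\pi_2=2^{-(m-1)/2-k}$ and $\pi_1=\pi/\pi_2$. For large $n$ we have $\pi_1<1$.

\begin{itemize}
\item Under $\Dno$, each term is present independently with probability $\pi$.
\item Under $\Dyes$, each family is \emph{active} independently with probability $\pi_1$. Each member of an active family is present independently with probability $\pi_2$, and no other terms are present.
\end{itemize}

For a point $x$ of weight $w$, let $P_w(j)$ be the fraction of the terms covering $x$ that have $\zeta_\omega(x)=j$.

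\begin{lemma}\label{lem:hyp}
If $n/2\le w\le n/2+W$ and $|j-m/2|\le2\sqrt m$, then $P_w(j)=\Theta(1/\sqrt m)$.
\end{lemma}
\begin{proof}
The distribution $P_w$ is hypergeometric, with $m$ draws from $n-m$ bits of which $w-m$ are ones. Its mean is within $m^2/n\le\sqrt m/8$ of $m/2$, and its variance is at most $m/4$. By Chebyshev's inequality, the stated range of $j$ has probability at least $3/4$. Within that range,
\[
\frac{P_w(j+1)}{P_w(j)}=\frac{m-j}{j+1}\cdot\frac{w-m-j}{n-w-m+j+1}=1\pm O\Big(\frac1{\sqrt m}+\frac mn\Big)=1\pm O\Big(\frac1{\sqrt m}\Big).
\]
So all the probabilities in the range agree up to a constant factor.
\end{proof}

\subsection{Distances to monotonicity}

\begin{lemma}\label{lem:yes}
Under $\Dyes$, $\E[\dist(f)]=O(k/\sqrt m)\cdot\vol(U)$.
\end{lemma}
\begin{proof}
Let $g$ agree with $f$ outside $U$. On $U$, let $g$ be the indicator of being covered by a present term. Then $g$ is monotone, and $g(x)\ne f(x)$ only if $x\in U$ is covered by a present term with $\zeta>m/2$.

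Fix $x\in U$ of weight $w$, and fix $j>m/2$. The terms that cover $x$ with $\zeta=j$ come from $\nu_wP_w(j)/(\pi2^j)$ families. Each of these families has a present member covering $x$ with probability at most $\pi_1\min(1,\pi_22^j)$. Hence
\[
\Pr[g(x)\ne f(x)]\le\sum_{j>m/2}\nu_wP_w(j)\min\big(1,2^{(m-1)/2+k-j}\big).
\]
By Lemma~\ref{lem:hyp}, the values $j\le m/2+2\sqrt m$ contribute $O(k/\sqrt m)$. The larger values contribute at most $2^{-\sqrt m}$.
\end{proof}

\begin{lemma}\label{lem:no}
Under $\Dno$, $\E[\dist(f)]=\Omega(\vol(U))$.
\end{lemma}
\begin{proof}
For $j<m/2$, the comparability graph between layers $j$ and $m-j$ of $\{0,1\}^m$ is regular and bipartite. Fix a perfect matching in each of these graphs.

Consider a term $\omega$ and a point $x$ covered by it, with
\[
n/2\le|x|\le n/2+W/2\qquad\text{and}\qquad m/2-\sqrt m\le\zeta_\omega(x)<m/2 .
\]
Let $y\ge x$ be obtained by applying the matching to the coordinates $b_1,\dots,b_m$. Then $|y|\le|x|+2\sqrt m$, so $y\in U$. Call $(\omega,x)$ \emph{clean} if $\omega$ is present and no other present term covers $y$. This has probability at least $\pi(1-\nu_{|y|})\ge\pi/2$.

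If $(\omega,x)$ is clean, then $(x,y)$ is a violated pair, and $\omega$ is the only present term that covers $x$ or $y$. So the violated pairs arising in this way are disjoint. By Lemma~\ref{lem:hyp}, each $x$ in the lower half of the slab lies in $\Omega(1)$ clean pairs $(\omega,x)$ in expectation. These points make up a constant fraction of $U$, since $W\le\sqrt n$. The lemma follows from Fact~\ref{fact:basic}(a).
\end{proof}

\subsection{Indistinguishability}

\begin{lemma}\label{lem:tv}
The acceptance probabilities of an adaptive $Q$-query algorithm under $\Dyes$ and $\Dno$ differ by at most $Q^22^{-k}$.
\end{lemma}
\begin{proof}
We may assume that the algorithm is deterministic, that it queries only points of $U$, and that $Q2^{-k}\le1$. We strengthen the oracle: a query $x$ \emph{inspects} all terms visible at $x$ and reveals which of them are present.

The probability of a transcript is the probability that the inspected terms have the statuses it records. Under both distributions this is a product over families. Consider a family with $i$ inspected present members and $u$ inspected absent members. At most $2^{(m-1)/2}$ of its members are visible at any one point, so $\pi_2u\le Q2^{-k}$. Under $\Dno$ the factor for this family is $\pi^i(1-\pi)^u$. Under $\Dyes$ there are two cases.
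\begin{itemize}
\item If $i=0$, the factor is $1-\pi_1+\pi_1(1-\pi_2)^u$. This is at least $(1-\pi)^u$, by convexity of $t\mapsto t^u$.
\item If $i\ge1$, the factor is $\pi_1\pi_2^i(1-\pi_2)^u$. This is at least $\pi^i(1-Q2^{-k})$.
\end{itemize}
So a transcript that reveals $N$ present terms is at least $1-NQ2^{-k}$ times as likely under $\Dyes$ as under $\Dno$. The total variation distance is therefore at most $Q2^{-k}\,\E_{\Dno}[N]$.

Under $\Dno$, the terms not yet inspected are independent of the past. So a query $x$ reveals at most $\nu_{|x|}\le1/2$ new present terms in expectation, and $\E_{\Dno}[N]\le Q/2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lower}}

Since $\dist(f)\le\vol(U)$, Lemma~\ref{lem:no} gives a constant $c_0>0$ with
\[
\Pr_{\Dno}\big[\dist(f)\ge c_0\vol(U)\big]\ge c_0 .
\]
Lemma~\ref{lem:yes} and Markov's inequality give a constant $C_0\ge1$ with
\[
\Pr_{\Dyes}\big[\dist(f)>C_0(k/\sqrt m)\vol(U)\big]\le c_0/4 .
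\]

Let $m$ be the largest odd integer that is at most $\min\{n^{2/3}/4,\;c_1\sqrt n/\alpha\}$. Here $c_1$ is a constant small enough to ensure $\alpha<c_0\vol(U)/2$. If $\alpha_0$ is small enough and $n$ is large, then $m\ge\sqrt n$ and $\sqrt m=\Theta(T(n,\alpha))$. Let $k=\lfloor c_0\sqrt m/(2C_0R)\rfloor$. If $k=0$, the theorem holds trivially for small $\gamma$, so assume $k\ge1$.

Given a $Q$-query $(R,\alpha)$-approximation algorithm, take the median of $O(1)$ runs to reduce its failure probability to $c_0/8$. Accept if the estimate is at least $c_0\vol(U)$. Under $\Dno$ this test accepts with probability at least $7c_0/8$. Under $\Dyes$ it accepts with probability at most $3c_0/8$, because
\[
RC_0(k/\sqrt m)\vol(U)+\alpha<c_0\vol(U).
\]
By Lemma~\ref{lem:tv}, $O(Q)^2\cdot2^{-k}\ge c_0/2$. Hence $Q=\Omega(2^{k/2})$, and $k=\Omega(T(n,\alpha)/R)$.\qed

\end{document}
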